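\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bW}{\mathbb W}
\newcommand{\bG}{\mathbb G}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gS}{\mathfrak S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sS}{\mathsf S}
\newcommand{\sd}{\mathsf d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
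\newcommand{\lam}{\lambda}
\newcommand{\hw}{\widehat w}
\newcommand{\tY}{\widetilde Y}
\newcommand{\dett}{{\det}_2}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Classical field limit of stable Bose gases]{Optimal rates and complete expansions in the classical field limit of stable Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the convergence of grand-canonical bosonic Gibbs states to the Wick-renormalized Hartree measure. We prove it for every strictly stable pair potential whose Fourier transform is a finite measure of arbitrary sign, with no cut-off on the particle number. The one-body Hamiltonian is only subject to a Schatten condition, so magnetic fields are allowed. We obtain optimal rates for the relative free energy, for the density matrices in Hilbert--Schmidt norm, and for the Wick-ordered density matrices in trace norm. For smooth potentials on the two- and three-dimensional torus we prove an asymptotic expansion to all orders and compute the first quantum correction to the free energy.
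\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{Hartree measure} attached to a positive operator $h$ on $L^2(\Omega)$ and to a pair potential $w$ is
\begin{equation}\label{eq:intro}
d\mu(u)=\frac1z\exp\Big(-\frac12\iint\wick{|u(x)|^2}\,w(x-y)\,\wick{|u(y)|^2}\,dx\,dy\Big)d\mu_0(u).
\end{equation}
Here $\mu_0$ is the Gaussian measure of covariance $h^{-1}$, and the colons indicate that the Gaussian mean has been subtracted. In dimensions two and three this mean is infinite. The measure $\mu$ describes a weakly interacting Bose gas on the verge of condensation, in a limit where the coupling constant and the inverse temperature both equal a small parameter $\lam$. We determine the accuracy of this description and the range of interactions for which it holds.

\medskip
\noindent\textbf{Earlier work.}
The problem was solved in one dimension in \cite{LNR15}, and for a modified Gibbs state in dimensions two and three in \cite{FKSS17}. For the true Gibbs state, Lewin, Nam and Rougerie \cite{LNR21} proved the convergence of the relative free energy, of all density matrices in Hilbert--Schmidt norm, and of the relative one-body density matrix in trace norm. They assume $\tr h^{-2}<\infty$, a bound on the commutators $[h,e^{ik\cdot x}]$, positivity of the heat kernel of $h$, and $0\le(1+|k|^2)\hw\in L^1$. Independently, Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS22} treated Schr\"odinger operators and continuous potentials with $\hw\ge0$. They also proved uniform convergence of the Wick-ordered kernels.

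Later works concern potentials that are singular \cite{NZZ26} or that shrink to a delta function \cite{FKSS25,NZZ25,JR26,CKRT26,Liang26}. They contain quantitative estimates tailored to these problems; see in particular Liang's comparison on the torus \cite{Liang26}. All of them assume $\hw\ge0$. L\"u \cite{Lu26} recently treated $\hw\le0$ on the torus, with a cut-off on the renormalized particle number. To our knowledge, the exact order of the error and the corrections to $\mu$ had not been determined. Nor had the limit been obtained in dimensions two and three, without cut-off, for a general smooth repulsive bump, whose Fourier transform changes sign.

\medskip
\noindent\textbf{Main results.}
We replace the condition $\hw\ge0$ by \emph{strict stability}. Stability is necessary for the quantum state to exist, and we show that strictness cannot simply be dropped. We also remove the commutator and heat kernel assumptions. In this generality, Theorem~\ref{thm:general} bounds the error in the free energy, and the trace-norm error in every Wick-ordered density matrix, by a constant times
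\[
\boxed{\delta(\lam)=\tr\min\big(\lam h^{-1},h^{-2}\big).}
\]
For the density matrices, when $\hw$ is not non-negative, we need $\tr h^{-p}<\infty$ for some $p<2$ instead of $p=2$. For smooth $w$ on the torus, Theorem~\ref{thm:torus} gives an expansion to all orders. In three dimensions it starts with
\[
\boxed{\log\frac{\cZ(\lam)}{\cZ_0(\lam)}=\log z-\frac{\zeta(1/2)}{16\pi^{3/2}}\Big(w(0)-\int\big\|w*\wick{|u|^2}\big\|_{L^2}^2\,d\mu(u)\Big)\sqrt\lam+O(\lam),}
\]
where $\cZ$ and $\cZ_0$ are the interacting and free partition functions. The number $\zeta(1/2)$ is known to physicists from the perturbative matching of the Bose gas with its dimensionally reduced theory \cite{AMT01}.

\medskip
\noindent\textbf{Method of proof.}
For $\hw\ge0$ we use the Hubbard--Stratonovich field of \cite{FKSS22}, which is white in imaginary time. We analyse it with Wiener chaos and singular value inequalities instead of Brownian paths. We approximate the quantum problem, to any power of $\delta$, by classical expectations of polynomial observables. These make sense for all strictly stable $w$, and we reach such $w$ by analytic continuation. The continuation only retains a fraction of the exponent in an error bound, which is harmless because the exponent is arbitrary.

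The continuation requires an a priori bound: large negative fluctuations of the renormalized density are rarer than any Gaussian tail. One-sided bounds for single Fourier modes are a key idea of \cite{Lu26}. We prove a version for the whole density and for general $h$, in the spirit of Nelson's argument \cite{Nelson66} and of the variational method of \cite{BG20}.

\section{Setting and definitions}

\subsection{One-body Hamiltonian}
Let $\Omega$ be an open subset of $\R^d$ or the torus $\bT^d=(\R/\Z)^d$, and let $\gH=L^2(\Omega)$. Let $h>0$ be self-adjoint with $\tr h^{-2}<\infty$ and eigenvalues $h_1\le h_2\le\dots$. The norm of the Schatten class $\gS^p$ is written $\|\cdot\|_p$. For $0<\lam\le1$ we put
\[
c=h^{-1},\qquad g=\frac{\lam}{e^{\lam h}-1},\qquad \omega=\min(1,\lam h),\qquad \delta=\tr(c^2\omega).
\]
Then $\delta\to0$ as $\lam\to0$. Elementary inequalities for $x/(e^x-1)$ give $g^2+\lam g\le c^2$, show that $c-g$ is comparable to $c\omega=\min(\lam,c)$, and yield
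\begin{equation}\label{eq:delta}
\lam\le C\delta,\qquad \lam\tr g\le2\delta,\qquad \delta\le C\|g-c\|_2,\qquad \delta\le\lam^{2-p}\tr h^{-p}
\end{equation}
for $1\le p\le2$. For $h=-\Delta+\kappa$ on the torus, $\delta\asymp\lam|\log\lam|$ if $d=2$ and $\delta\asymp\sqrt\lam$ if $d=3$, while $\|g-c\|_2\asymp\lam^{1-d/4}$.

\subsection{Interactions}
Throughout the paper $w(x)=\int e^{ik\cdot x}d\hw(k)$, where $\hw$ is a finite, real, even measure on $\R^d$, carried by $2\pi\Z^d$ in the periodic case. Let $v$ be its total variation. The Jordan decomposition of $\hw$ gives $w=w_+-w_-$. With $e_k(x)=e^{ik\cdot x}$ and $\rho(\varphi)=\int\varphi\,d\rho$, we define for finite real measures $\rho$ on $\Omega$
\[
D_w(\rho)=\frac12\iint w(x-y)\,d\rho(x)d\rho(y)=\frac12\int|\rho(e_k)|^2d\hw(k),\qquad \|\rho\|_\cE^2=\int|\rho(e_k)|^2d|\hw|(k).
\]
Let $\cE$ be the resulting real Hilbert space, and $\cK\subset\cE$ the closure of the cone of positive measures.

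\begin{definition}[\textbf{Stability}]\mbox{}\\
The potential $w$ is \emph{stable} if $D_w(\rho)\ge0$ for all finite positive measures $\rho$. It is \emph{strictly stable} if $w-\eps w_-$ is stable for some $\eps>0$.\hfill$\diamond$
\end{definition}

The first notion is the usual one \cite{Ruelle}. The following potentials are strictly stable.
\begin{itemize}
\item Every $w$ with $\hw\ge0$.
\item If $\Omega$ is bounded or a torus, every $w$ such that $D_w>0$ on the probability measures on $\overline\Omega$, by compactness. This includes $w\ge0$ with $w(0)>0$.
\item On $\R^d$, every $w$ with $|\hw(k)|\le C(1+|k|)^{-d-1}$ that is superstable, meaning $D_w(\rho)\ge C^{-1}\sum_Q\rho(Q)^2$ for $\rho\ge0$, the sum running over unit cubes. Indeed $\hw_-$ is dominated by the Fourier transform of a bounded and exponentially decaying Bessel kernel, so $D_{w_-}(\rho)\le C\sum_Q\rho(Q)^2$. Superstability holds if $w\ge0$ and $w(0)>0$.
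\end{itemize}

\subsection{Quantum model}
On the $n$-particle sector of the bosonic Fock space over $\gH$, let $\eta=\sum_{i=1}^n\delta_{x_i}$. With $\varrho(x)=g(x,x)$, the renormalized interaction is the multiplication operator $\bW=D_w(\lam\eta-\varrho)$. We set
\[
\boxed{\Gamma_\lam=\frac{e^{-\lam\dG(h)-\bW}}{\cZ(\lam)},\qquad \cZ(\lam)=\tr e^{-\lam\dG(h)-\bW},}
\]
and write $\Gamma_0$, $\cZ_0(\lam)$ when $w=0$. This is the state of \cite[Theorem 4.2]{LNR21}. Up to a constant, its Hamiltonian is
\[
\dG\Big(h-w*\varrho+\tfrac\lam2w(0)\Big)+\lam\sum_{i<j}w(x_i-x_j),
\]
at temperature $1/\lam$. For $h=-\Delta+\kappa$ on the torus the counter-term is a chemical potential, and we recover the state of \cite[Theorem 3.1]{LNR21}.

The density matrices of $\bigoplus_n\Gamma_n$ are $\Gamma^{(k)}=\sum_n\binom nk\tr_{k+1\to n}\Gamma_n$, so that $\lam^k\Gamma_0^{(k)}=g^{\otimes k}$. Tensor products of operators are always compressed to the symmetric subspace. The \emph{Wick-ordered density matrices} are, as in \cite{FKSS22} up to normalization,
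\begin{equation}\label{eq:wick}
\widehat\Gamma^{(k)}_\lam=\sum_{l=0}^k\binom kl\lam^l\Gamma_\lam^{(l)}\otimes(-g)^{\otimes(k-l)}.
\end{equation}
In particular $\widehat\Gamma_\lam^{(1)}=\lam(\Gamma^{(1)}_\lam-\Gamma_0^{(1)})$.

\subsection{Classical model}
We realize $\mu_0$ as the law of $u=c^{1/2}\xi$, where $\xi$ is complex white noise on $\gH$. For $Y\in\gS^2$, the centred quadratic form $\wick{\langle\xi,Y\xi\rangle}$ is defined by finite-rank approximation, and its $L^2$ norm is $\|Y\|_2$. The renormalized density is the $\cE$-valued random variable $\rho_u$ given by $\rho_u(\varphi)=\wick{\langle\xi,c^{1/2}\varphi c^{1/2}\xi\rangle}$. Its norm has moments of all orders. The meaning of \eqref{eq:intro} is
\[
\boxed{d\mu=z^{-1}e^{-D_w(\rho_u)}d\mu_0.}
\]
Lemma~\ref{lem:apriori} shows that $z$ and $\cZ(\lam)$ are finite for strictly stable $w$. The operators $\gamma^{(k)}_\mu=\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu$ are defined by their matrix elements. We define $\widehat\gamma_\mu^{(k)}$ by \eqref{eq:wick}, with $\gamma_\mu^{(l)}/l!$ and $c$ in place of $\lam^l\Gamma_\lam^{(l)}$ and $g$.

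\section{Main results}

\subsection{Homogeneous gas}
Let
\[
\alpha_d=\frac{\zeta(d/2-1)}{(4\pi)^{d/2}},\qquad\text{so that}\qquad \alpha_2=-\frac1{8\pi},\quad\alpha_3=\frac{\zeta(1/2)}{8\pi^{3/2}}.
\]

\begin{theorem}[\textbf{Expansion to all orders}]\label{thm:torus}\mbox{}\\
Let $d=2,3$, $\kappa>0$ and $h=-\Delta+\kappa$ on $\bT^d$. Let $w\in C^\infty(\bT^d)$ be strictly stable, and put
\[
m(w)=w(0)-\int\|w*\rho_u\|_{L^2}^2\,d\mu(u).
\]

\noindent(\textbf{1}) \underline{Free energy:} there are numbers $a_j$ and polynomials $p_j$ such that, in the sense of asymptotic series as $\lam\to0^+$,
\[
\log\frac{\cZ(\lam)}{\cZ_0(\lam)}\sim\log z-\frac{\alpha_d}2\,m(w)\,\lam^{2-d/2}+
\begin{cases}\sum_{j\ge2}\lam^jp_j(\log\lam)&\text{for }d=2,\\[1mm]
\sum_{j\ge2}a_j\lam^{j/2}&\text{for }d=3.\end{cases}
\]

\noindent(\textbf{2}) \underline{Density matrices:} for $k\ge1$ and $f,f'\in C^\infty(\bT^d)$, the matrix element $k!\lam^k\langle f^{\otimes k},\Gamma_\lam^{(k)}f'^{\otimes k}\rangle$ has an expansion of the same form. With $\cO=\langle f,u\rangle^k\langle u,f'\rangle^k$, for $d=3$ it equals
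\[
\int\cO\,d\mu+\frac{\alpha_3}2\sqrt\lam\;\mathrm{Cov}_\mu\big(\cO,\|w*\rho_u\|^2_{L^2}\big)+O(\lam).
\]
\end{theorem}

We make two comments.

\smallskip
\noindent\textbf{1.} In three dimensions, the first correction to the density matrices amounts to replacing $w$ by $w-\alpha_3\sqrt\lam\,w*w$ in the classical model.

\smallskip
\noindent\textbf{2.} Let $w\ne0$. Strict stability gives $w(0)>0$. The function $t\mapsto m(tw)$ is real analytic for $t>0$ and equals $tw(0)+O(t^2)$ near $0$. Hence the error in the free energy is exactly of order $\lam^{2-d/2}$, except for a discrete set of coupling strengths. Likewise, for $k=1$ and $f=f'=1$ the covariance in (2) is positive at weak coupling, because $\mathrm{Cov}_{\mu_0}(|\langle1,u\rangle|^2,|\rho_u(e_q)|^2)=2\kappa^{-2}(|q|^2+\kappa)^{-1}$.

\subsection{General statement}

\begin{theorem}[\textbf{Classical field limit with optimal rates}]\label{thm:general}\mbox{}\\
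Let $h>0$ satisfy $\tr h^{-2}<\infty$, let $w$ be strictly stable, and let $0<\lam\le1$.

\smallskip
\noindent(\textbf{1}) \underline{Relative free energy:}
\[
\Big|\log\frac{\cZ(\lam)}{\cZ_0(\lam)}-\log z\Big|\le C\delta.
\]
Assume next that $\hw\ge0$, or that $\tr h^{-p}<\infty$ for some $p<2$. Then the following holds for all $k\ge1$.

\smallskip
\noindent(\textbf{2}) \underline{Wick-ordered density matrices in trace norm:}
\[
\big\|\widehat\Gamma_\lam^{(k)}-\widehat\gamma_\mu^{(k)}\big\|_1\le C_k\delta.
\]

\noindent(\textbf{3}) \underline{Density matrices in Hilbert--Schmidt norm:}
\[
\big\|k!\lam^k\Gamma_\lam^{(k)}-\gamma^{(k)}_\mu\big\|_2\le C_k\|g-c\|_2 .
\]
For $k=1$ the left side equals $(1+o(1))\|g-c\|_2$.

\smallskip
If $\hw\ge0$, the constants depend only on $k$, $\tr h^{-2}$ and $w(0)$, locally uniformly.
\end{theorem}

\noindent\textbf{1.} The theorem contains \cite[Theorems 3.1 and 4.2]{LNR21}. It also applies to $h=(-i\nabla+A)^2+V$, hence to rotating gases. For $\hw\ge0$, the uniformity of the constants allows $h$ to depend on $\lam$, as does the mean-field Hamiltonian in \cite[Theorem 3.4]{LNR21}.

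\smallskip
\noindent\textbf{2.} The condition with $p<2$ holds for the Dirichlet or periodic Laplacian on a bounded domain when $d\le3$, and for the traps $|x|^s$, $s>2d/(4-d)$, of \cite{LNR21}. We do not know whether it can be removed from (2) and (3) for general strictly stable $w$.

\smallskip
\noindent\textbf{3.} On $\bT^3$ the rate $\delta\asymp\sqrt\lam$ is attained in (1) and (2), by Theorem~\ref{thm:torus}. The next statement shows that the logarithm in $\delta$ is also needed in the uniform bound (1) on $\bT^2$, and that the main assumptions cannot be dropped.

\begin{proposition}[\textbf{Optimality}]\label{prop:sharp}\mbox{}
\begin{itemize}
\item[(i)] If $w$ is not stable, then $\cZ(\lam)=\infty$ for every $\lam$.
\item[(ii)] Let $h=-\Delta+\kappa$ on $\bT^2$ or $\bT^3$. If $w\ge0$ is smooth, non-zero and vanishes near the origin, then $w$ is stable but $z=\infty$.
\item[(iii)] If $\tr e^{-\beta h}<\infty$ for all $\beta>0$ but $\tr h^{-2}=\infty$, then $\cZ(\lam)/\cZ_0(\lam)\to0$ for $w\equiv1$.
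\item[(iv)] The supremum of the left side in Theorem~\ref{thm:general}(1), over $\hw\ge0$ with $w(0)=1$, is at least $C^{-1}\lam\tr g$. For the Laplacian on $\bT^2$ or $\bT^3$ this is of order $\delta$.
\end{itemize}
\end{proposition}

\section{Proof strategy}

\subsection{A holomorphic family of interactions}
Fix $1<t_1<t_2$ such that $w_+-t_2w_-$ is stable, and set
\[
w_s=w_++s^2w_-,\qquad D_s=D_{w_s},\qquad s\in\cS:=\{s\in\mathbb C:|s|^2<t_1\}.
\]
For real $s$ we have $\hw_s\ge0$, and $s=i$ gives $w$. Let $\sd(\rho)$ be the distance from $\rho$ to $\cK$ in $\cE$. The function $\sd$ is convex and $1$-Lipschitz, and it does not increase when a positive measure is added to $\rho$.

On $\cK$ we have $D_{w_-}\le D_{w_+}/t_2$, hence $D_{w_+}-t_1D_{w_-}\ge\frac14(1-t_1/t_2)\|\cdot\|_\cE^2$. Write a general $\rho$ as an element of $\cK$ plus a remainder of norm $\sd(\rho)$ and apply the Cauchy--Schwarz inequality. We find a constant $a$ such that
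\begin{equation}\label{eq:lower}
\Re D_s(\rho)\ge-a\,\sd(\rho)^2\qquad\text{for all }\rho\in\cE,\ s\in\cS.
\end{equation}

We shall use the two-constants theorem \cite[Theorem 4.3.7]{Ransford} in the following form. If $f$ is holomorphic on $\cS$ with values in a Banach space, then
\begin{equation}\label{eq:two}
\|f(s)\|\le\Big(\sup_{[0,1]}\|f\|\Big)^{\vartheta}\Big(\sup_\cS\|f\|\Big)^{1-\vartheta},
\end{equation}
where $\vartheta>0$ can be chosen independently of $f$ and uniformly for $s$ in a compact subset of $\cS$.

\subsection{Organization of the proofs}
Section~\ref{sec:apriori} bounds the quantum and classical problems on all of $\cS$. Section~\ref{sec:field} represents the quantum problem by an auxiliary field for real $s$. Section~\ref{sec:compare} constructs the polynomial approximations and proves Theorem~\ref{thm:general}. Section~\ref{sec:expand} gives the expansion for real $s$, and Section~\ref{sec:end} concludes.

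For a random variable $X$ with values in a normed space, $X=O(\eps)$ means that $(\bE\|X\|^q)^{1/q}\le C_q\eps$ for all $q<\infty$, uniformly in $\lam$ and in the values of $s$ considered. The notation $o(\eps)$ is understood similarly. Such bounds can be multiplied, by H\"older's inequality. Standard facts on Schatten norms and determinants are taken from \cite{Simon}.

\section{Classical measures and a priori bounds}\label{sec:apriori}

\begin{lemma}[\textbf{Negative density fluctuations}]\label{lem:negative}\mbox{}\\
For every $a>0$,
\[
\sup_{0<\lam\le1}\tr\big[\Gamma_0\,e^{a\,\sd(\lam\eta-\varrho)^2}\big]<\infty,\qquad\int e^{a\,\sd(\rho_u)^2}d\mu_0<\infty.
\]
\end{lemma}

\begin{proof}
By scaling we may take $v=1$, so that $\|\rho\|_\cE$ is at most the total variation of $\rho$. We use three known facts.
\begin{itemize}
\item In the state $\Gamma_0$, the configuration $\eta$ is a Poisson process with random intensity $|\phi|^2/\lam$, where $\phi=g^{1/2}\xi\in\gH$ \cite{Macchi}.
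\item If $\bP(\phi\in\cA)\ge1/2$, then with probability at least $1-e^{-R^2}$ we have $\phi=X+f$ for some $X\in\cA$ and $\|g^{-1/2}f\|\le R$ \cite{Borell}.
\item A compensated Poisson sum in a Hilbert space, with jumps of norm at most $b$ and total variance at most $V$, has norm larger than $r$ with probability at most $2\exp(-r^2/(2V+2br))$. This is the Poisson limit of \cite[Theorem 3.4]{Pinelis}.
\end{itemize}

We always have $\sd(\lam\eta-\varrho)\le\tr g\le2\delta/\lam$. It is therefore enough to show, for each $A>0$, that
\begin{equation}\label{eq:tail}
\bP\big(\sd(\lam\eta-\varrho)>4r\big)\le3e^{-Ar^2}\qquad\text{for }\lam\le\lam_A\text{ and }r_A\le r\le2\delta/\lam.
\end{equation}

\noindent\textbf{Step 1: The Gaussian field.}
Let $P\neq0$ be a finite-rank spectral projection of $h$ such that $Q=1-P$ satisfies $\|c\|_2\|Qc\|_2\le1/(32A)$. Put $n(X)^2=\int\|c^{1/2}e_kQX\|^2d|\hw|(k)$. Then $\bE\,n(\phi)^2\le\|c\|_2\|Qc\|_2$ and
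\[
\big\|2\Re(\overline f\,QX)\big\|_\cE\le2n(X)\|h^{1/2}f\|.
\]
By Markov's inequality, $\phi$ belongs with probability at least $1/2$ to the set $\cA$ of those $X$ for which
\[
\|X\|^2\le8\tr g,\quad\|PX\|^2\le8\tr(Pc),\quad\big\||X|^2-\varrho\big\|_\cE^2\le8\tr c^2,\quad n(X)^2\le\frac1{4A}.
\]
Since $g\le c$, outside an event of probability $e^{-Ar^2}$ we can write $\phi=X+f$ with $X\in\cA$ and $\|h^{1/2}f\|\le\sqrt A\,r$. Fix such a $\phi$ and such a decomposition.

Let $\eps=8\tr(Pc)/r$, which is at most $1$ for $r$ large, and let
\[
m=\big(|X|^2+2\Re(\overline fX)+\eps|f|^2\big)_+\le|\phi|^2.
\]
Completing a square gives $m-\varrho\ge(|X|^2-\varrho)+2\Re(\overline f\,QX)-\eps^{-1}|PX|^2$. Hence $\sd(m-\varrho)\le3r$ for $r$ large.

\smallskip
\noindent\textbf{Step 2: The Poisson noise.}
Let $\theta=m/|\phi|^2\in[0,1]$, with $\theta=0$ where $\phi=0$. As $\eta\ge\theta\eta$, we have
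\[
\sd(\lam\eta-\varrho)\le\|\lam\theta\eta-m\|_\cE+3r.
\]
Given $\phi$, the measure $\lam\theta\eta-m$ is a compensated Poisson sum with jumps of norm at most $\lam$ and variance $\lam\int\theta^2|\phi|^2$. Where $|f|\le2|X|$ we have $\theta|\phi|\le3|X|$. Elsewhere $|\phi|\ge|f|/2$, so $\theta|\phi|=m/|\phi|\le5|X|+2\eps|f|$. The variance is therefore at most $C\lam(\|X\|^2+\eps^2\|f\|^2)\le C_A\delta$. Since $\lam r\le2\delta$, the conditional probability that $\|\lam\theta\eta-m\|_\cE>r$ is at most $2\exp(-r^2/(C_A'\delta))$. This proves \eqref{eq:tail}, because $\delta\to0$.

\smallskip
\noindent\textbf{Step 3: The classical bound.}
By convexity of $\sd$ and the conditional Jensen inequality, $\bE\exp(a\,\sd(|\phi|^2-\varrho)^2)$ is bounded in $\lam$. Since $g^{1/2}\to c^{1/2}$ in $\gS^4$, we have $|\phi|^2-\varrho\to\rho_u$ in $L^2(\mu_0;\cE)$. Fatou's lemma concludes the proof.
\end{proof}

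Let $\bG_s=\exp(-\lam\dG(h)-D_s(\lam\eta-\varrho))$, defined sector by sector. Let $\Phi_k(s)$ be the right side of \eqref{eq:wick} with $\Gamma_\lam$ replaced by $\bG_s/\cZ_0$. Thus $\Phi_0(i)=\cZ/\cZ_0$ and $\Phi_k(i)=\Phi_0(i)\widehat\Gamma^{(k)}_\lam$.

\begin{lemma}[\textbf{A priori bounds}]\label{lem:apriori}\mbox{}\\
The functions $e^{-D_s(\rho_u)}$, $s\in\cS$, are dominated by a function lying in every $L^q(\mu_0)$, $q<\infty$. The maps $\Phi_k$ are holomorphic on $\cS$ in trace norm, with $\|\Phi_k(s)\|_1\le C_k\lam^{-k}$. Finally, $z$ and $\cZ/\cZ_0$ are at least $\exp(-v\tr c^2/2)$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:lower} and Lemma~\ref{lem:negative}. On each sector, $D_s(\lam\eta-\varrho)$ is a bounded perturbation. The Trotter formula and H\"older's inequality show that removing its imaginary part can only increase the trace norm of $\bG_s$. By the Golden--Thompson inequality and \eqref{eq:lower},
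\[
\sum_n(\lam n)^k\big\|\bG_s|_n\big\|_1\le\cZ_0\tr\big[\Gamma_0\,(\lam\mathcal N)^ke^{a\,\sd(\lam\eta-\varrho)^2}\big]\le C_k\cZ_0(1+\tr g)^k,
\]
where $\mathcal N$ is the particle number. In the last step we used the Cauchy--Schwarz inequality and Lemma~\ref{lem:negative}. This gives the second claim.

By Wick's theorem, $\|\lam\eta-\varrho\|_\cE^2$ has mean at most $v\tr(g^2+\lam g)\le v\tr c^2$ in the state $\Gamma_0$. The same bound holds for $\|\rho_u\|_\cE^2$ under $\mu_0$. The Peierls--Bogoliubov and Jensen inequalities give the last claim.
\end{proof}

\section{The auxiliary field}\label{sec:field}

Expand $k\mapsto\cos(k\cdot x)+\sin(k\cdot x)$ in real orthonormal bases of $L^2(\hw_+)$ and $L^2(\hw_-)$. This gives real functions $a_j$, indexed by two disjoint sets $J_\pm$, with
\[
w_\pm(x-y)=\sum_{j\in J_\pm}a_j(x)a_j(y),\qquad\sum_ja_j(x)^2=v.
\]
Put $b_j=a_j$ on $J_+$ and $b_j=sa_j$ on $J_-$. With independent real Brownian motions $\beta_j$, let
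\[
W(\tau)=\sum_j\beta_j(\tau)b_j,\qquad\sigma=W(1).
\]
We view these functions as multiplication operators. They need not be bounded. From now on $\bE$ is the expectation over the $\beta_j$.

\begin{lemma}[\textbf{Rearrangement}]\label{lem:rearr}\mbox{}\\
Let $f_0,\dots,f_m$ be bounded, non-negative, non-increasing functions of $h$. Then
\begin{align}
\sum_{j_1,\dots,j_m}\|f_ma_{j_m}f_{m-1}\cdots a_{j_1}f_0\|_2^2&\le v^m\|f_0\cdots f_m\|_2^2,\label{eq:rearr}\\
\|f_1Mf_0\|_1&\le\|f_0f_1\|_2\|M\|_2\qquad\text{for }M\in\gS^2.\label{eq:horn}
\end{align}
\end{lemma}

\begin{proof}
Horn's inequality says that the singular values of a product are weakly majorized by the products of the singular values. With the Cauchy--Schwarz inequality it gives \eqref{eq:horn}.

For \eqref{eq:rearr} we may assume $f_0$ has finite rank, by monotone convergence. The map $\Psi(M)=v^{-1}\sum_ja_jMa_j$ is positive, unital and trace preserving. By Ky Fan's principle, it does not increase the sum of the $n$ largest eigenvalues of $M\ge0$. Let $M_0=f_0^2$ and $M_l=f_l\Psi(M_{l-1})f_l$. Weak majorization is preserved under multiplication by a non-increasing non-negative sequence. By Horn's inequality and induction, the eigenvalues of $M_l$ are weakly majorized by those of $(f_0\cdots f_l)^2$. The left side of \eqref{eq:rearr} is $v^m\tr M_m$.
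\end{proof}

Write $T(\tau)=e^{-\tau\lam h}$ and $T=T(1)$. Define $I_0(t,t')=T(t-t')$ and the It\^o integrals
\[
I_m(t,t')=\int_{t'<\tau_1<\dots<\tau_m<t}T(t-\tau_m)\,dW(\tau_m)\,T(\tau_m-\tau_{m-1})\cdots dW(\tau_1)\,T(\tau_1-t').
\]
Put $I_m=I_m(1,0)$. On the $m$-th Wiener chaos, the $L^q$ norm is at most $C_q^m$ times the $L^2$ norm \cite[Chapter 5]{Janson}. By Minkowski's inequality the same holds for Hilbert-valued variables. The It\^o isometry and \eqref{eq:rearr} therefore give, for $f,f'$ as in Lemma~\ref{lem:rearr},
\begin{equation}\label{eq:chaos}
\|fI_m(t,t')f'\|_{L^q(\gS^2)}\le\frac{C_q^m}{\sqrt{m!}}\|ff'T(t-t')\|_2,\qquad\|fI_mf\|_{L^q(\gS^1)}\le\frac{C_q^m}{\sqrt{m!}}\tr(f^2T).
\end{equation}
The second bound follows from the first and from $I_m=\sum_lI_{m-l}(1,\frac12)I_l(\frac12,0)$. We can thus define the trace-class operators
\begin{equation}\label{eq:U}
U=e^{-\lam^2w_s(0)/2}\sum_{m\ge0}(i\lam)^mI_m,\qquad V=\frac{U-T}\lam .
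\end{equation}

\begin{lemma}[\textbf{Representation of the Gibbs state}]\label{lem:rep}\mbox{}\\
Let $s$ be real. Then $\|U\|\le\|T\|<1$ almost surely. The variables
\[
F=e^{-i\tr(g\sigma)}\frac{\det(1-T)}{\det(1-U)},\qquad\cG=\frac{\lam U}{1-U}
\]
satisfy $|F|\le1$ and, for all $k\ge0$,
\begin{equation}\label{eq:rep}
\cZ_0^{-1}\lam^k\bG_s^{(k)}=\bE\big[F\cG^{\otimes k}\big],\qquad\Phi_k(s)=\bE\big[F(\cG-g)^{\otimes k}\big].
\end{equation}
Moreover $\cG-g=O(1)$ in $\gS^1$.
\end{lemma}

\begin{proof}
Let $\sS(M)=\bigoplus_nM^{\otimes n}$. For $M\in\gS^1$ with $\|M\|<1$, the $k$-body density matrix of $\sS(M)$ is $\det(1-M)^{-1}(M/(1-M))^{\otimes k}$.

For even $N$, let $W_n=W(\frac nN)-W(\frac{n-1}N)$ and
\[
U_N=T(\tfrac1N)e^{i\lam W_N}\cdots T(\tfrac1N)e^{i\lam W_1}.
\]
The $W_n$ are real and independent, and $\bE e^{i\rho(W_n)}=e^{-D_s(\rho)/N}$. Hence
\begin{equation}\label{eq:trotter}
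\Big(\sS\big(T(\tfrac1N)\big)e^{-D_s(\lam\eta-\varrho)/N}\Big)^N=\bE\big[e^{-i\tr(g\sigma)}\sS(U_N)\big].
\end{equation}
H\"older's inequality gives $\|U_N\|\le\|T\|$, $\|U_N\|_1\le\tr T$ and $\|\sS(U_N)\|_1\le\cZ_0$.

Expand each $e^{i\lam W_n}$ in iterated It\^o integrals. Then $U_N$ is given by \eqref{eq:U}, except that in the factors $T(\cdot)$ each $\tau_l$ is rounded down to a multiple of $1/N$. The same is true of the two half-products forming $U_N$, and \eqref{eq:rearr} bounds their kernels uniformly in $N$. For distinct times these kernels converge, because $T(\cdot)$ is $\gS^2$-continuous on $(0,1]$. By dominated convergence each half-product converges in $L^2(\gS^2)$. Hence $U_N\to U$ in $L^1(\gS^1)$, and the bounds on $U$ and $F$ follow.

The same argument with the Dyson series shows that the left side of \eqref{eq:trotter} tends to $\bG_s$ in trace norm on each sector. Its trace norm there is at most that of $\sS(T)$, since $D_s\ge0$. We can thus pass to the limit in the density matrices of \eqref{eq:trotter}. This gives the first identity in \eqref{eq:rep}, and the second follows by the binomial formula.

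Finally, let
\[
G=\frac\lam{1-T}=g+\lam .
\]
The resolvent identity gives $\cG-g=GVG+GV\lam(1-U)^{-1}VG$, and $\|\lam(1-U)^{-1}\|\le\|G\|\le C$. By \eqref{eq:chaos}, $GV$ and $VG$ are $O(\|g\|_2)$ in $\gS^2$, and $GVG=O(\tr(g^2+\lam g))$ in $\gS^1$. This proves the last claim.
\end{proof}

\section{Comparison with the classical field}\label{sec:compare}

\subsection{Reduction to a trace-class perturbation}
In this subsection $s\in\cS$ is arbitrary. Let $K=G^{1/2}$ and
\[
Y=KVK,\qquad Y_0=ic^{1/2}\sigma c^{1/2},\qquad Y_1=iKI_1K,\qquad Y_2=Y-Y_1.
\]
We have $1-U=(1-T)^{1/2}(1-Y)(1-T)^{1/2}$ and $\tr Y_1=i\tr(g\sigma)$. With $\dett(1-Y)=\det((1-Y)e^Y)$, this gives for real $s$
\begin{equation}\label{eq:FY}
F=\dett(1-Y)^{-1}e^{\tr Y_2},\qquad\cG-g=K\big((1-Y)^{-1}-1\big)K.
\end{equation}
The classical counterpart of $Y$ is $Y_0$. The difference $Y_1-Y_0$ is in general of size $\sqrt\delta$ in $\gS^2$. To do better, we split it in the eigenbasis of $h$ as
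\[
Y_1-Y_0=\Delta_L+\Delta_R,
\]
where $\Delta_L$ retains the entries $(p,q)$ with $p\ge q$ and $\Delta_R$ the others.

\begin{lemma}[\textbf{Weighted estimates}]\label{lem:weights}\mbox{}
\begin{itemize}
\item[(i)] $Y_0=O(1)$ in $\gS^2$, and $Y_2=O(\delta)$ in $\gS^1$.
\item[(ii)] $\omega^{1/2}Y_0$, $Y_0\omega^{1/2}$, $\omega^{-1/2}\Delta_L$ and $\Delta_R\omega^{-1/2}$ are $O(\sqrt\delta)$ in $\gS^2$.
\item[(iii)] $KY_1K-c^{1/2}Y_0c^{1/2}=O(\delta)$ in $\gS^1$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $Y_0$ follows from \eqref{eq:rearr}. By \eqref{eq:U} and \eqref{eq:chaos} with $f=K$, we have $Y_2=O(\lam\tr g)=O(\delta)$.

Since $c\omega=\min(\lam,c)$ is non-increasing in $h$, \eqref{eq:rearr} gives
\begin{equation}\label{eq:key}
\sum_j\big\|(c\omega)^{1/2}a_jc^{1/2}\big\|_2^2\le v\delta.
\end{equation}
This proves (ii) for $Y_0$. Next let $\chi_\tau(x)=(x/(1-e^{-x}))^{1/2}e^{-\tau x}$. Then
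\[
(Y_1-Y_0)_{pq}=\frac i{\sqrt{h_ph_q}}\int_0^1\big(\chi_{1-\tau}(\lam h_p)\chi_\tau(\lam h_q)-1\big)\,dW_{pq}(\tau).
\]
For $0<x\le y$ we claim that $\int_0^1|\chi_{1-\tau}(x)\chi_\tau(y)-1|^2d\tau\le C\min(1,y)^2$. For $y\le1$ this is Taylor's formula. For $y>1$ it follows from
\[
\int_0^1\chi_{1-\tau}(x)^2\chi_\tau(y)^2d\tau\le C\frac{(1+x)(1+y)e^{-2x}}{1+y-x}\le C.
\]
Let $\omega_{pq}=\min(1,\lam\max(h_p,h_q))$. By the It\^o isometry and \eqref{eq:key},
\[
\bE\sum_{p,q}\frac{|(Y_1-Y_0)_{pq}|^2}{\omega_{pq}}\le C\sum_{j,p,q}\frac{\omega_{pq}|(a_j)_{pq}|^2}{h_ph_q}\le C\delta.
\]
This completes (ii), since all these variables are Gaussian.

For (iii), let $g_\tau=GT(\tau)$. The operator in question is $i\int_0^1(g_{1-\tau}\,dW\,g_\tau-c\,dW\,c)$. By symmetry it suffices to integrate over $\tau\le1/2$, where
\[
|g_\tau-c|\le2\lam,\qquad|g_{1-\tau}-c|\le2c\omega,\qquad\lam g_{1-\tau}\le Cc^2\omega.
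\]
Write the integrand as $(g_{1-\tau}-c)\,dW\,c+g_{1-\tau}\,dW\,(g_\tau-c)$. The first term integrates to $(c\omega)^{1/2}Mc^{1/2}$, with $M=O(\sqrt\delta)$ in $\gS^2$ by \eqref{eq:key}. The second integrates to $c\omega^{1/2}M'$, with $\bE\|M'\|_2^2\le C\|c\omega^{1/2}\|_2^2=C\delta$. Both are $O(\delta)$ in $\gS^1$, by \eqref{eq:horn}.
\end{proof}

We now remove $\Delta_L$ and $\Delta_R$ by multiplying on the side where their weight is useful. Define $\tY$ and $\Theta$ by
\[
\boxed{1-\tY=(1+\Delta_R)(1-Y)(1+\Delta_L),\qquad\Theta=\tY-Y_0.}
\]
Define also
\begin{gather*}
A=K\big[(1+\Delta_L)(1+\tY)(1+\Delta_R)-1\big]K,\qquad B=K(1+\Delta_L)\tY,\qquad B'=\tY(1+\Delta_R)K,\\
A_0=c^{1/2}Y_0c^{1/2},\qquad B_0=c^{1/2}Y_0,\qquad B_0'=Y_0c^{1/2}.
\end{gather*}

\begin{lemma}[\textbf{Errors of order $\delta$}]\label{lem:delta}\mbox{}\\
The operators $\Theta$ and $A-A_0$ are $O(\delta)$ in $\gS^1$, and $B-B_0$, $B'-B_0'$ are $O(\delta)$ in $\gS^2$. Moreover $A_0=O(1)$ in $\gS^1$, and $B_0,B_0'=O(1)$ in $\gS^2$.
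\end{lemma}

\begin{proof}
The last claim follows from Lemma~\ref{lem:weights}(i) and \eqref{eq:horn}. Expanding the product gives
\[
\Theta=Y_2-\Delta_R\Delta_L+\Delta_RY+Y\Delta_L+\Delta_RY\Delta_L.
\]
By Lemma~\ref{lem:weights}, the operators $\Delta_L$, $\Delta_R$, $\omega^{1/2}Y$ and $Y\omega^{1/2}$ are $O(\sqrt\delta)$ in $\gS^2$. Writing $\Delta_RY=(\Delta_R\omega^{-1/2})(\omega^{1/2}Y)$, and similarly for $Y\Delta_L$, we obtain the bound on $\Theta$.

From $c\le G\le c+\lam$ we get $0\le K-c^{1/2}\le(\lam\omega)^{1/2}$ and $K\omega^{1/2}\le\sqrt{2\lam}$. Hence $(K-c^{1/2})Y_0$, $Y_0(K-c^{1/2})$, $K\Delta_L$ and $\Delta_RK$ are $O(\sqrt{\lam\delta})=O(\delta)$ in $\gS^2$. The remaining claims follow from Lemma~\ref{lem:weights}(iii) and the identities
\begin{align*}
B-B_0&=(K-c^{1/2})Y_0+K\Theta+K\Delta_L\tY,\\
A-KY_1K&=K\big[\Theta+\Delta_L\Delta_R+\Delta_L\tY(1+\Delta_R)+\tY\Delta_R\big]K,
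\end{align*}
together with the analogous one for $B'$.
\end{proof}

\subsection{Polynomial approximation}
Take $\xi$ independent of the Brownian motions. For $A\in\gS^1$ and $B,B'\in\gS^2$, define the trace-class operator
\[
\cP_k(A,B,B')=\sum_{l=0}^k\binom kl\frac1{l!}\,A^{\otimes(k-l)}\otimes\big(|B\xi\rangle\langle B'^*\xi|\big)^{\otimes l},
\]
and put $\cP^0_k=\cP_k(A_0,B_0,B_0')$. In this subsection the $O$ notation refers to the joint law of $W$ and $\xi$. Recall that $B\xi$ and $\langle\xi,\Theta\xi\rangle$ have $L^q(\mu_0)$ norms at most $C_q\|B\|_2$ and $C_q\|\Theta\|_1$.

\begin{lemma}[\textbf{Approximation to any order}]\label{lem:poly}\mbox{}\\
For all $k\ge0$ and $N\ge2$ there is a random operator $\cP^N_k$, holomorphic in $s\in\cS$, with the following properties.
\begin{itemize}
\item[(i)] For fixed $\xi$, it lies in the Wiener chaoses of $(\beta_j)$ of order at most $n$, where $n$ depends only on $k$ and $N$.
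\item[(ii)] $\cP_k^N-\cP_k^0=O(\delta)$ in $\gS^1$, for $s\in\cS$.
\item[(iii)] For real $s$, $\big\|\Phi_k(s)-\bE\int e^{i\rho_u(\sigma)}\cP^N_k\,d\mu_0\big\|_1\le C\delta^N$.
\end{itemize}
For real $s$, $\bE\int e^{i\rho_u(\sigma)}\cP^0_k\,d\mu_0$ equals $z\widehat\gamma_\mu^{(k)}$ for the potential $w_s$.
\end{lemma}

\begin{proof}
Let $s$ be real. Then $Y_0$ is anti-self-adjoint and $\wick{\langle\xi,Y_0\xi\rangle}=i\rho_u(\sigma)$. If $\|\Theta\|_1\le1/4$, then $\int e^{2|\langle\xi,\Theta\xi\rangle|}d\mu_0\le2$. The finite-dimensional Gaussian formula therefore passes to the limit and gives
\begin{equation}\label{eq:gauss}
\int e^{\wick{\langle\xi,\tY\xi\rangle}}\,\cP_k(A,B,B')\,d\mu_0=\dett(1-\tY)^{-1}\big(A+B(1-\tY)^{-1}B'\big)^{\otimes k}.
\end{equation}

We first use this with $Y_0,A_0,B_0,B_0'$. The operator on the right is then $\cG_0-c$, where $\cG_0=c^{1/2}(1-Y_0)^{-1}c^{1/2}$, and the prefactor is $F_0=\dett(1-Y_0)^{-1}$. Since $\bE e^{i\rho_u(\sigma)}=e^{-D_s(\rho_u)}$, Gaussian integration also gives $z\gamma_\mu^{(l)}=l!\,\bE[F_0\cG_0^{\otimes l}]$. This proves the last assertion.

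Now let $\cA$ be the event on which $\|\Theta\|_1$, $\|\Delta_L\|_2$ and $\|\Delta_R\|_2$ are at most $1/4$. By Markov's inequality, $\bP(\cA^c)$ is smaller than any power of $\delta$. On $\cA$,
\[
(1-Y)^{-1}=(1+\Delta_L)\big(1+\tY+\tY(1-\tY)^{-1}\tY\big)(1+\Delta_R),
\]
so \eqref{eq:FY} becomes $\cG-g=A+B(1-\tY)^{-1}B'$. With $J=\dett(1+\Delta_L)\dett(1+\Delta_R)$, we have
\[
\dett(1-\tY)=J\,\dett(1-Y)\,e^{\tr(\Theta-Y_2)}.
\]
Indeed, this is the multiplicativity of the determinant when all perturbations are trace class, and it extends by continuity. Combining with \eqref{eq:FY} and \eqref{eq:gauss}, we obtain on $\cA$ the exact formula
\begin{equation}\label{eq:exact}
\boxed{F(\cG-g)^{\otimes k}=\int e^{i\rho_u(\sigma)}\,J\,e^{\langle\xi,\Theta\xi\rangle}\,\cP_k(A,B,B')\,d\mu_0.}
\end{equation}

We define $\cP^N_k$, for all $s\in\cS$, by three truncations of $Je^{\langle\xi,\Theta\xi\rangle}\cP_k(A,B,B')$.
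\begin{itemize}
\item In each factor of $J$ we keep the terms of degree less than $2N$ of the Taylor series of $\dett(1+\Delta)$. The linear term vanishes. The term of degree $m$ is at most $C\|\Delta\|_2^m$, by Cauchy's estimate and $|\dett(1+\Delta)|\le e^{\|\Delta\|_2^2/2}$.
\item We keep the first $N$ terms of the exponential series.
\item In the resulting polynomial in $Y_0,\Delta_L,\Delta_R,Y_2$, we replace $Y_2$ by the sum of its chaos components of order at most $N$. By \eqref{eq:chaos} this changes $Y_2$ by $O(\lam^{N-1}\delta)=O(\delta^N)$ in $\gS^1$. It changes $\Theta$, $A$, $B$ and $B'$ by the same order.
\end{itemize}
Holomorphy and (i) are clear, and (ii) follows from Lemma~\ref{lem:delta}. On $\cA$, the truncations change \eqref{eq:exact} by $O(\delta^N)$. The event $\cA^c$ contributes $O(\delta^N)$ to both terms in (iii), because $\cP_k^N$ and $F(\cG-g)^{\otimes k}$ are $O(1)$ in $\gS^1$. With \eqref{eq:rep}, this proves (iii).
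\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
We claim that
\begin{equation}\label{eq:goal}
\big\|\Phi_k(i)-z\widehat\gamma_\mu^{(k)}\big\|_1\le C_k\delta
\end{equation}
for $k=0$, and for $k\ge1$ under the additional assumption. If $\hw\ge0$, nothing depends on $s$ and this is Lemma~\ref{lem:poly} with $N=2$. The constants in Sections~\ref{sec:field} and~\ref{sec:compare} then depend only on $\tr h^{-2}$ and $v=w(0)$.

In general, let $r_j=\rho_u(b_j)$, so that $\frac12\sum_jr_j^2=D_s(\rho_u)$ and $\sum_j|r_j|^2\le C\|\rho_u\|^2_\cE$. Let $E_n$ be the sum of the chaos components of order at most $n$ of
\[
\exp\Big(i\sum_jr_j\beta_j(1)+\frac12\sum_jr_j^2\Big).
\]
It is a polynomial in $s$, and $\bE|E_n|^2\le C(1+\|\rho_u\|_\cE)^{2n}$. For $\cP$ of order at most $n$, define
\[
L_s(\cP)=\int e^{-D_s(\rho_u)}\,\bE[E_n\cP]\,d\mu_0.
\]
For real $s$, orthogonality of the chaoses gives $L_s(\cP)=\bE\int e^{i\rho_u(\sigma)}\cP\,d\mu_0$. For all $s\in\cS$, Lemma~\ref{lem:apriori} and the Cauchy--Schwarz inequality give
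\begin{equation}\label{eq:L}
\|L_s(\cP)\|_1\le C_n\Big(\bE\int\|\cP\|_1^2\,d\mu_0\Big)^{1/2}.
\end{equation}

The map $\Phi_k(s)-L_s(\cP_k^N)$ is holomorphic. Its trace norm is at most $C\delta^N$ on $[0,1]$ and at most $C\lam^{-k}$ on $\cS$. By \eqref{eq:two}, its norm at $s=i$ is at most $C\delta^{\vartheta N}\lam^{-k}$. This is $O(\delta)$ for large $N$ if $k=0$, and also if $\delta\le C\lam^{2-p}$ with $p<2$.

Next, $\|L_i(\cP_k^N-\cP^0_k)\|_1\le C\delta$ by \eqref{eq:L} and Lemma~\ref{lem:poly}(ii). Finally $L_i(\cP_k^0)=z\widehat\gamma_\mu^{(k)}$. Indeed, the matrix elements of both sides, taken for the potential $w_s$, are holomorphic in $s$ and agree for real $s$. This proves \eqref{eq:goal}.

Statements (1) and (2) follow from \eqref{eq:goal} and the lower bounds in Lemma~\ref{lem:apriori}. Inverting \eqref{eq:wick} gives
\[
\lam^k\Gamma_\lam^{(k)}=\sum_l\binom kl\widehat\Gamma_\lam^{(l)}\otimes g^{\otimes(k-l)},
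\]
and the same formula holds on the classical side. With \eqref{eq:delta} this yields (3).

For $k=1$ the difference in (3) is $g-c$, up to an error of norm $O(\delta)$. For every $M$,
\[
\delta\le\lam\sum_{p\le M}h_p^{-1}+C\Big(\sum_{p>M}h_p^{-2}\Big)^{1/2}\|g-c\|_2 .
\]
As $\|g-c\|_2/\lam\to\infty$, we get $\delta=o(\|g-c\|_2)$.\qed

\section{Expansion of the auxiliary problem on the torus}\label{sec:expand}

We now work in the setting of Theorem~\ref{thm:torus}, with $s\in[0,1]$ and $\lam\le1/2$. All bounds are uniform in $s$. Momenta belong to $2\pi\Z^d$, and $h(p),c(p),g(p)$ denote the Fourier multipliers.

A random variable is \emph{tame} if it is independent of $\lam$ and has all moments finite. Differential operators will always have smooth random coefficients whose Sobolev norms are tame. A \emph{monomial} is $\lam^{j/2}$ if $d=3$, and $\lam^j(\log\lam)^l$ if $d=2$, with $j\in\Z$ and $l\ge0$. A quantity \emph{has an expansion} if, for every $N$, it is a finite combination of monomials with tame coefficients, up to $O(\lam^N)$. Sums and products of such quantities have an expansion.

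\subsection{The propagator}

\begin{lemma}[\textbf{Symbol expansion}]\label{lem:symbol}\mbox{}\\
There are differential operators $Q_j$ of order at most $j$ such that, for all $r,N\ge0$ and all large enough $M$,
\[
h^r\Big(V-\sum_{j\le M}\lam^jQ_jT\Big)h^r=O(\lam^N)\quad\text{in }\gS^2.
\]
For $j\ge1$, $Q_j$ is a commutator of $h$ with a differential operator, plus an operator of order at most $j-1$. With $\sigma_1=\int_0^1(1-\tau)\,dW(\tau)$,
\[
Q_0=i\sigma,\qquad Q_1=-\tfrac12\sigma^2-i[h,\sigma_1].
\]
\end{lemma}

\begin{proof}
Write $W=\sum_k\widehat W_ke_k$. Then $I_me_p$ is the sum over $k_1,\dots,k_m$ of $e_{p+q_m}$ times the iterated integral, against $d\widehat W_{k_1}\cdots d\widehat W_{k_m}$, of
\[
e^{-\lam h(p)-y},\qquad y=\lam\sum_{l=0}^mt_l\,(2p\cdot q_l+|q_l|^2).
\]
Here $q_l=k_1+\dots+k_l$, and the time increments $t_l$ add up to $1$. Expand $e^{-y}$ by Taylor's formula. The term $y^n$ contributes to $V$ a factor $\lam^{m-1+n}$ times a differential operator of order at most $n$, applied to $T$. Expanding also the prefactor in \eqref{eq:U} and collecting powers of $\lam$ defines the $Q_j$.

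For $m=1$ the $n$-th term is an $n$-fold commutator with $h$. All other contributions to $Q_j$ have order at most $j-1$. The formula for $Q_1$ uses $\int_{\tau_1<\tau_2}dW\,dW=(\sigma^2-w_s(0))/2$.

To bound the remainder, let $\Lambda=\prod_l(1+|k_l|)$ and $\pi_p=1+\sqrt\lam|p|$. Then $|y|\le3\sqrt\lam\,\pi_p\Lambda^2$ and $\pi_p\le\Lambda\pi_{p+q_l}$ for all $l$. Since $\lam h(p)+y=\lam\sum_lt_lh(p+q_l)$, the Taylor remainder of order $n$ is bounded, for every $R$, by
\[
|y|^n\max\big(e^{-\lam h(p)},e^{-\lam h(p)-y}\big)\le C_{n,R}\,\lam^{n/2}\Lambda^{2n+R}\pi_p^{\,n-R}.
\]
The same bound holds for the $n$-th Taylor term. All moments of $\hw_s$ are finite. By the It\^o isometry, the corresponding part of $h^rI_mh^r$ has $L^q(\gS^2)$ norm at most $C^m(m!)^{-1/2}\lam^{n/2-2r-d/4}$. Take the remainder of order $M+1$ and sum over $m$. All discarded terms together are $O(\lam^{M/2-2r-d/4})$.
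\end{proof}

Call a family of random operators $A_\lam$ \emph{regular of order $a$} if there are operators $A_0,A_1,\dots$ with the following property. For all $J\ge0$ and $r\in\R$, as maps between the Sobolev spaces $H^r$ and $H^{r-a-2J}$, the norm of $A_J$ is tame and
\[
A_\lam-\sum_{j<J}\lam^jA_j=O(\lam^J).
\]
Orders add under products. If $a+2J<-d$, then $\tr A_\lam=\sum_{j<J}\lam^j\tr A_j+O(\lam^J)$.

\begin{lemma}[\textbf{Regularity}]\label{lem:regular}\mbox{}\\
The family $X=VG$ is regular of order $-2$, with
\[
X_0=i\sigma c,\qquad X_1=-\tfrac i2\sigma(1-X_0)-i[h,\sigma_1]c.
\]
The family $R_t=(1-tX)^{-1}$ is regular of order $0$, uniformly in $t\in[0,1]$, with leading term $R_t^0=(1-tX_0)^{-1}$.
\end{lemma}

\begin{proof}
All derivatives of $x/(e^x-1)$ are bounded on $[0,\infty)$, and this function decays exponentially. Hence $\lam^jg$ is regular of order $-2-2j$, and $g=c-\lam/2+\cdots$. By Lemma~\ref{lem:symbol}, $X$ equals $\sum_{j\le M}\lam^jQ_jg$ up to an error that is as small and as smoothing as we wish. This gives the first claim.

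The operator $U_t=(1-t)T+tU$ has norm at most $e^{-\lam\kappa}$, and $R_t=1+tV\lam(1-U_t)^{-1}$. Lemma~\ref{lem:symbol} gives $V=O(1)$ on $L^2$, so $R_t=O(1)$ on $L^2$. The same is true of $R^0_t=1+it\sigma(h-it\sigma)^{-1}$. The identity
\[
R_t=\sum_{m<2n}(tX)^m+(tX)^nR_t(tX)^n
\]
and its analogue for $R^0_t$ extend these bounds to every $H^r$. Finally we iterate $R_t=R_t^0+tR_t^0(X-X_0)R_t$, in which $(X-X_0)/\lam$ is regular of order $0$.
\end{proof}

\subsection{The determinant}
We have $F=e^{\ell}$ where, for any $M\ge2$,
\begin{equation}\label{eq:ell}
\ell=-i\tr(g\sigma)+\sum_{m=1}^{M-1}\frac{\tr X^m}m+\int_0^1t^{M-1}\tr(X^MR_t)\,dt.
\end{equation}
Similarly $F_0=e^{\ell_0}$, with $\ell_0=\frac12\tr X_0^2+\int_0^1t^2\tr(X_0^3R_t^0)\,dt$.

\begin{lemma}[\textbf{Existence of the expansion}]\label{lem:exist}\mbox{}\\
The random variable $\ell$ has an expansion.
\end{lemma}

\begin{proof}
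The last term in \eqref{eq:ell} is a polynomial in $\lam$ up to $O(\lam^{M-2})$, by Lemma~\ref{lem:regular}. In the other terms we insert Lemma~\ref{lem:symbol} and compute the traces in Fourier variables. The Fourier coefficients of the $Q_j$ decay rapidly. It therefore suffices to expand
\[
\sum_pp^\alpha\prod_{l=1}^mg(p+q_l)
\]
for a multi-index $\alpha$, with coefficients and remainders bounded by powers of $\Lambda=1+\max_l|q_l|$.

Let $\mathsf g(x)=\lam/(e^{\lam x}-1)$ and $\eps_l=h(p+q_l)-h(p)$, so that $|\eps_l|\le C\Lambda^2(1+|p|)$. Apply Taylor's formula of order $n$ to $t\mapsto\prod_l\mathsf g(h(p)+t\eps_l)$ on $[0,1]$.

\smallskip
\noindent\textbf{Step 1: The remainder.}
It is an average over $t$ of products $\prod_l\eps_l^{n_l}\mathsf g^{(n_l)}(x_l)$ with $\sum n_l=n$. Here $x_l=h(p)+t\eps_l$ is within a factor $C\Lambda^2$ of $h(p)$. For all $x>0$ and $J$,
\[
\mathsf g^{(\nu)}(x)=\sum_{j<J}C_{\nu j}\lam^jx^{j-1-\nu}+O(\lam^Jx^{J-1-\nu}).
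\]
Inserting this gives a polynomial in $\lam$ plus $O(\lam^J)$. The coefficients and the error are bounded by $C\Lambda^C(1+|p|)^{|\alpha|+2mJ-n}$, which is summable in $p$ for large $n$.

\smallskip
\noindent\textbf{Step 2: The Taylor polynomial.}
It is a combination of sums $\sum_pp^{\alpha'}\varphi(\lam h(p))$, with coefficients that are polynomials in $\lam$ and the $q_l$. Each $\varphi$ is a polynomial in $1/(e^x-1)$ without constant term. Thus $\varphi(x)=\sum_{\nu\ge1}P(\nu)e^{-\nu x}$ for a polynomial $P$.

By Poisson summation, $\sum_pp^{\alpha'}e^{-th(p)}=t^{-d/2-|\alpha'|}f(t)$, where $f$ is smooth on $[0,\infty)$ and decays rapidly with all its derivatives. We are left with sums
\[
\sum_{\nu\ge1}(\nu\lam)^bf(\nu\lam),\qquad b\in\Z-d/2.
\]
These are treated by the classical Mellin method, see e.g.\ \cite{Zagier}. Their Mellin transform in $\lam$ is $\zeta(y)\widetilde f(y+b)$. The Mellin transform $\widetilde f$ has at most simple poles at $0,-1,-2,\dots$ and decays rapidly in vertical strips. Shifting the contour gives an expansion in $\lam^{-1}$ and $\lam^{b+j}$, $j\ge0$. A logarithm appears only from a double pole at $y=1$, which requires $d=2$.
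\end{proof}

\begin{lemma}[\textbf{First correction}]\label{lem:first}\mbox{}\\
We have $\ell-\ell_0=-\frac12\alpha_d\lam^{2-d/2}\|\sigma\|_{L^2}^2+o(\lam^{2-d/2})$.
\end{lemma}

\begin{proof}
We take $M=3$ in \eqref{eq:ell} and write $\approx$ for equality up to $o(\lam^{2-d/2})$. We use two facts. First, for $n\ge0$,
\begin{equation}\label{eq:sum}
\sum_p(1+|p|)^ng(p)\le C\lam^{1-(n+d)/2}|\log\lam|.
\end{equation}
Second, $[h,\sigma_1]$ has an antisymmetric kernel. Its trace against any sufficiently smoothing operator with symmetric kernel therefore vanishes.

\smallskip
\noindent\textbf{Linear term.}
A commutator with $h$ has zero trace against $g$. By Lemma~\ref{lem:symbol} and \eqref{eq:sum}, the terms $\lam^j\tr(Q_jg)$ with $j\ge2$ are $O(\lam^{(5-d)/2}|\log\lam|)$. Hence
\[
\tr X-i\tr(g\sigma)\approx-\tfrac\lam2\tr(\sigma^2g).
\]

\noindent\textbf{Quadratic term.}
For $j+j'\ge2$, we bound one factor $g$ by $c$ and use \eqref{eq:sum} with $n=j+j'-2$. This gives $\lam^{j+j'}\tr(Q_jgQ_{j'}g)=O(\lam^{3-d/2}|\log\lam|)$. Since $g\sigma g$ is symmetric and $g\to c$ in $\gS^2$,
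\[
\tfrac12\tr X^2\approx-\tfrac12\tr(\sigma g\sigma g)-\tfrac{i\lam}2\tr(\sigma^2c\sigma c).
\]

\noindent\textbf{Cubic term.}
The family $X^3R_t$ is regular of order $-6$. After subtracting its first two terms, it is $O(\lam)$ as an operator of order $-4$ and $O(\lam^2)$ as an operator of order $-2$. By interpolation it is $O(\lam^{5/4})$ as an operator of order $-7/2$, hence in $\gS^1$. By cyclicity of the trace, the coefficient of $\lam$ in the last term of \eqref{eq:ell} is
\[
\int_0^1\frac d{dt}\tr\big(t^3X_1X_0^2R^0_t\big)\,dt=\tr(X_1X_0^2R_1^0)=\tfrac i2\tr(\sigma^2c\sigma c).
\]
Here we used the formula for $X_1$ and the symmetry of $cX_0^2R^0_1=(h-i\sigma)^{-1}-c-ic\sigma c$. This cancels the imaginary part of the quadratic term.

\smallskip
\noindent\textbf{Conclusion.}
We have obtained $\ell-\ell_0\approx-\frac12\sum_k|\widehat\sigma(k)|^2\Pi(k)$, where
\begin{align*}
\Pi(k)&=\sum_p\big(\lam g(p)+g(p)g(p+k)-c(p)c(p+k)\big)\\
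&=\lam^2\sum_p\psi(\lam h(p))-\frac12\sum_p\Big(\big(g(p+k)-g(p)\big)^2-\big(c(p+k)-c(p)\big)^2\Big)
\end{align*}
and $\psi(x)=e^x(e^x-1)^{-2}-x^{-2}$. Note that $|\psi(x)|\le C\min(1,x^{-2})$. As functions of the energy, $g$ and $c$ have derivatives bounded by $c^2$, and $g-c$ has derivative $-\lam^2\psi(\lam h)$. The last sum is therefore at most
\[
C(1+|k|)^C\sum_pc(p)\min(\lam^2,c(p)^2)\le C(1+|k|)^C\lam^{3-d/2}|\log\lam|.
\]
The first is a Riemann sum. After division by $\lam^{2-d/2}$ it converges to
\[
\frac1{(4\pi)^{d/2}\Gamma(d/2)}\int_0^\infty x^{d/2-1}\psi(x)\,dx=\alpha_d.
\]
The last equality is the continuation to $0<y<2$ of $\int_0^\infty x^{y-1}\sum_\nu\nu e^{-\nu x}dx=\Gamma(y)\zeta(y-1)$.
\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

\begin{lemma}[\textbf{Continuation of expansions}]\label{lem:continue}\mbox{}\\
Let $f_\lam$ be holomorphic on $\cS$, with $|f_\lam|\le C\lam^{-k}$. If $f_\lam(s)$ has an expansion uniformly in $s\in[0,1]$, then it has one for every $s\in\cS$, with holomorphic coefficients.
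\end{lemma}

\begin{proof}
Let $a_{\mathfrak m}(s)$, $s\in[0,1]$, be the coefficient of a monomial $\mathfrak m$, and let $j$ be the exponent of $\lam$ in $\mathfrak m$. For $N>j$, consider the monomials needed to approximate $f_\lam$ up to $O(\lam^N)$. Include all lower powers of the logarithm, so that their span is dilation invariant, and let $n$ be its dimension.

Sampled along a geometric sequence, this span is the solution space of a linear recurrence of order $n$. There is thus a unique element of it that agrees with $f_\cdot(s)$ at $\lam,\lam/2,\dots,\lam/2^{n-1}$. Its coefficient $a_{\mathfrak m}(\lam,s)$ is holomorphic in $s$. Rescaling to $\lam=1$, and absorbing logarithms into one power of $\lam$, we find
\[
\sup_\cS|a_{\mathfrak m}(\lam,\cdot)|\le C\lam^{-k-j-1},\qquad\sup_{[0,1]}|a_{\mathfrak m}(\lam,\cdot)-a_{\mathfrak m}|\le C\lam^{N-j-1}.
\]
Given a compact subset of $\cS$, take $N$ large. Applying \eqref{eq:two} to consecutive differences shows that $a_{\mathfrak m}(2^{-\nu},\cdot)$ converges uniformly on that set as $\nu\to\infty$. Hence $a_{\mathfrak m}$ extends holomorphically to $\cS$.

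Now subtract from $f_\lam$ its expansion up to $O(\lam^N)$. The difference is $O(\lam^N)$ on $[0,1]$ and $O(\lam^{-k-1})$ on any smaller disc. By \eqref{eq:two} on that disc, it is $O(\lam^{\vartheta N-k-1})$ at any given point, and $N$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $s\in[0,1]$. Since $\Re\ell\le0$ and $\Re\ell_0\le0$, Taylor's formula gives
\[
\Big|F-F_0\sum_{j<n}\frac{(\ell-\ell_0)^j}{j!}\Big|\le|\ell-\ell_0|^n.
\]
By Lemmas~\ref{lem:exist} and~\ref{lem:first}, $F$ has an expansion, which begins with $F_0(1-\frac12\alpha_d\lam^{2-d/2}\|\sigma\|^2_{L^2})$. The family $\cG=GR_1-\lam$ is regular of order $0$ with leading term $\cG_0$. So $\langle f,\cG f'\rangle$ has an expansion in integer powers of $\lam$. By \eqref{eq:rep}, the function
\[
k!\lam^k\cZ_0^{-1}\langle f^{\otimes k},\bG_s^{(k)}f'^{\otimes k}\rangle=k!\,\bE\big[F\langle f,\cG f'\rangle^k\big]
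\]
has an expansion for every $k\ge0$. By the bounds in the proof of Lemma~\ref{lem:apriori}, Lemma~\ref{lem:continue} applies to it, so the expansion persists at $s=i$.

It remains to identify the first terms. For fixed $u$, the variables $\sigma(x)$ and $\rho_u(\sigma)$ are jointly Gaussian, with covariance $(w_s*\rho_u)(x)$. Therefore
\[
k!\,\bE\big[F_0\langle f,\cG_0f'\rangle^k\|\sigma\|_{L^2}^2\big]=\int\cO\,\Big(w_s(0)-\int_{\bT^d}(w_s*\rho_u)^2dx\Big)e^{-D_s(\rho_u)}d\mu_0 .
\]
Multiplied by $-\alpha_d/2$, this is the coefficient of $\lam^{2-d/2}$ when $k=0$ or $d=3$. The constant term is $\int\cO\,e^{-D_s(\rho_u)}d\mu_0$. Both expressions are holomorphic on $\cS$ by Lemma~\ref{lem:apriori}, so they remain valid at $s=i$. Coefficients that vanish on $[0,1]$ vanish at $s=i$ as well. Taking the logarithm for $k=0$, and dividing by $\cZ/\cZ_0$ for $k\ge1$, proves the theorem.
\end{proof}

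\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) By approximation, there is a normalized $f$ in the form domain of $h$ with $D_w(|f|^2)<0$. The expectation of $\lam\dG(h)+\bW$ in $f^{\otimes n}$ is $\lam^2n^2D_w(|f|^2)+O(n)$, which tends to $-\infty$.

(ii) Take a smooth real $f\ne0$ such that $w(x-y)=0$ for $x,y$ in its support, and let $\varphi=w*f^2\ge0$. For $R>0$ we have $\rho_{u+Rf}=\rho_u+2Rf\Re u+R^2f^2$. By the support condition,
\[
D_w(\rho_{u+Rf})=D_w(\rho_u)+2R\,\rho_u\big(w*(f\Re u)\big)+R^2\rho_u(\varphi).
\]
The Cameron--Martin formula gives
\[
z=\int\exp\big(-D_w(\rho_{u+Rf})-2R\Re\langle hf,u\rangle-R^2\langle f,hf\rangle\big)\,d\mu_0 .
\]
As $R\to\infty$, the integrand tends to infinity on the event $\rho_u(\varphi)<-\langle f,hf\rangle$. Now $\rho_u(\varphi)=\sum_n\nu_n(|\xi_n|^2-1)$, with independent standard complex Gaussians $\xi_n$ and with $\nu_n\ge0$ the eigenvalues of $c^{1/2}\varphi c^{1/2}$. Since $\sum\nu_n=\infty$ and $\sum\nu_n^2<\infty$, this variable is unbounded below. The event has positive probability, and Fatou's lemma gives $z=\infty$.

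(iii) The ratio $\cZ/\cZ_0$ is the average, over a standard Gaussian $t$, of the characteristic function of $\lam\mathcal N-\tr g$ in the state $\Gamma_0$. With $n_p=(e^{\lam h_p}-1)^{-1}$, its modulus is
\[
\prod_p\big(1+4\sin^2(\lam t/2)\,n_p(1+n_p)\big)^{-1/2}.
\]
Each factor is at most $1$ and tends to $(1+t^2h_p^{-2})^{-1/2}$. The product thus tends to $0$ for $t\ne0$.

(iv) Take $w(x)=\cos(k\cdot x)$ and let $|k|\to\infty$ at fixed $\lam$. Then $\int D_w(\rho_u)\,d\mu_0=\frac12\|c^{1/2}e_kc^{1/2}\|_2^2\to0$, so $z\to1$. On the $n$-particle sector, $\bW\to\lam^2n/2$ weakly-$*$ in $L^\infty$. Since the free semigroup is compact, the Dyson series of the trace converges term by term, and $\bW\ge0$ allows us to sum over $n$. Hence
\[
-\log\frac{\cZ}{\cZ_0}\longrightarrow\sum_p\log\big(1+(1-e^{-\lam^2/2})n_p\big)\ge C^{-1}\lam\tr g,
\]
where we used that $\lam^2n_p\le1/h_1$.
\end{proof}

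\end{document}
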